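\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname*{res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathbb H}
\newcommand{\ep}{\epsilon}
\newcommand{\bPhi}{\mathbf\Phi}
\newcommand{\bPsi}{\mathbf\Psi}

\begin{document}

\begin{center}
{\Large\bf Spinon Expansion and Long Distance Asymptotics\\[2mm]
for the XXZ Chain with $|q|=1$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
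\noindent
The longitudinal correlation function of the massless XXZ chain with $0<\Delta<1$ is proved to be the sum of its multi-spinon contributions, which are given by solutions of the quantum Knizhnik-Zamolodchikov equation with $|q|=1$. From this expansion we derive the Luther-Peschel law $\langle\sigma^z_0\sigma^z_n\rangle\sim(-1)^nA\,n^{-1/\eta}$, where $\Delta=-\cos\pi\eta$ and $0<A<\infty$.
\end{abstract}

\section{Introduction}

This paper determines the long distance behavior of the longitudinal correlation function of the massless XXZ chain. We do so by expanding it in solutions of the quantum Knizhnik-Zamolodchikov ($q$KZ) equation with $|q|=1$.

The Hamiltonian is
\[
\mathcal H=\sum_j\bigl(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\sigma^z_j\sigma^z_{j+1}\bigr),\qquad \Delta=-\cos\pi\eta,\quad \tfrac12<\eta<1 .
\]
In \cite{LuP}, Luther and Peschel predicted that in the ground state
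\begin{equation}\label{LP}
\langle\sigma^z_0\sigma^z_n\rangle\simeq-\frac1{\pi^2\eta\,n^2}+(-1)^n\frac A{n^{1/\eta}} .
\end{equation}
In our range of $\eta$ the alternating term is the dominant one.

Two $q$KZ equations with $|q|=1$ are attached to the model. The first was solved by Jimbo and Miwa \cite{JM}, who proposed their solution as the ground state correlation functions. Their formula was derived from the Bethe Ansatz in \cite{KMT}, and the condensation of Bethe roots used there is proved in \cite{Koz}. It writes the left side of \eqref{LP} through $(n+1)$-fold integrals, in which no power law is visible. The second is Smirnov's equation for the sine-Gordon form factors \cite{Sm}. By analogy with the massive regime \cite{DFJMN}, its solutions are expected to give the matrix elements of $\sigma^z$ between the vacuum and a complete set of spinon states \cite{JKM,CKSW}. In \cite{MT}, Miwa and Takeyama constructed a complete system of solutions for equations of this kind, with a fixed number of variables. For correlation functions one needs completeness of the states, that is, control of a sum over all numbers of variables.

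We prove that the spinon expansion of $\langle\sigma^z_0\sigma^z_n(t)\rangle$ converges and is exact (Theorem \ref{expansion}). From it we derive \eqref{LP}, with a precise meaning for each of the two terms (Theorem \ref{main}). The amplitude $A$ is a convergent series of non-negative terms, and the first term is explicit and positive. We do not prove the closed formula for $A$ conjectured by Lukyanov \cite{Lu}, and we do not treat $\Delta<0$, where bound states appear.

For small $|\Delta|$, asymptotics of the shape \eqref{LP} were obtained by the renormalization group in \cite{BM}. At nonzero magnetic field they were derived in \cite{KKMST}, assuming the convergence of certain series. Convergence of the six-vertex height function to the Gaussian free field was recently proved in \cite{DKLM} for the range corresponding to $\frac12\le\Delta\le1$, and the preprint \cite{OAI} treats the whole critical range. This gives the first term of \eqref{LP} in an averaged form. The alternating term is lost in the averaging. To our knowledge it had not been established beyond small $|\Delta|$.

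We start from an elliptic face model, in which the rapidities lie on a circle of length $L$. Reaching the massless chain from an elliptic model is the method of \cite{JKM,CKSW}. We use the vertex operators of Lukyanov and Pugai \cite{LP}, with the heights shifted by a half period as in \cite{PS}. Our first step is to show that they are then unitary for every real value of the anisotropy. The inner product comes from an analogue of the Liouville reflection \cite{ZZ}. The type II operators become wedge-local fields of the kind studied in \cite{Le}, and completeness follows from the bicommutant theorem. Estimates on the lattice show that no weight escapes as $L\to\infty$.

The alternating term comes from states with an odd number of spinons near each Fermi point. The $q$KZ equation determines how fast a form factor decays when the two groups are separated. We make this decay uniform in the number of spinons by a maximum principle. Besides standard facts of analysis, we quote only the formula \eqref{JM} and the relations in Proposition \ref{rel}.

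In Section 2 we set up the equation and prove the maximum principle. Unitarity is proved in Section 3, and completeness in Section 4. Section 5 deals with the limit $L\to\infty$. The decay of the form factors is studied in Section 6, and \eqref{LP} is obtained in Section 7. Formulas for theta functions and contractions are collected in the Appendix.

\section{The $q$KZ equation}

Set
\[
r=\frac1{1-\eta},\qquad s=r-1,\qquad h=\frac1{4\eta},\qquad h'=\frac12-h .
\]
Then $\Delta=\cos\frac\pi r$, $s>1$ and $h'>0$. Let $V=\C v_+\oplus\C v_-$, with $v_\pm$ orthonormal.

The ground state $\langle\,\cdot\,\rangle$ is the limit of the ground states of even periodic chains. It is given by the following formula \cite{JM,KMT,Koz}. Let $a,a'\in\{\pm\}^n$ have equal sums. Introduce a variable of sign $+$ for each site $j$ with $a'_j=+$, in decreasing order of $j$. Then introduce a variable of sign $-$ for each site with $a_j=-$, in increasing order of $j$. Let $\alpha_l$ be the $l$-th variable, $e_l$ its sign and $j_l$ its site. Then
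\begin{multline}\label{JM}
\langle E_{a'_1a_1}\otimes\cdots\otimes E_{a'_na_n}\rangle
=C_n\prod_{l=1}^n\Bigl(e_l\int_{\R+\frac{\pi i}2e_l}d\alpha_l\Bigr)\\
\times\prod_{l=1}^n\frac{\sh^{j_l-1}\frac{\alpha_l-\pi ie_l}r\,\sh^{n-j_l}\frac{\alpha_l}r}{\sh^n\alpha_l}
\prod_{l<l'}\frac{\sh(\alpha_{l'}-\alpha_l)}{\sh\frac{\alpha_{l'}-\alpha_l+\pi i}r},
\end{multline}
where $C_n$ is fixed by $\langle1\rangle=1$.

The spinon scattering matrix $S(\theta)\in\operatorname{End}(V\otimes V)$ is the sine-Gordon one. Put $\mathbf c_\pm=v_+\otimes v_-\pm v_-\otimes v_+$. The vectors $v_b\otimes v_b$ are eigenvectors with eigenvalue $S_0$, and $\mathbf c_\pm$ are eigenvectors with eigenvalues $S_\pm$, where
\begin{gather}
S_0(\theta)=-\exp\Bigl(i\int_0^\infty\frac{dt}t\,\frac{\sh(s-1)t}{\ch t\,\sh st}\sin\frac{2t\theta}\pi\Bigr),\label{S0}\\
S_+=S_0\,\frac{\sh\frac{\pi i+\theta}{2s}}{\sh\frac{\pi i-\theta}{2s}},\qquad
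S_-=S_0\,\frac{\ch\frac{\pi i+\theta}{2s}}{\ch\frac{\pi i-\theta}{2s}} .\nonumber
\end{gather}
It is unitary for real $\theta$, and $S(0)=-1$. Let $\delta_0=\min(1,s-1)$. For $|\Im\theta|\le\delta_0$ the matrices $S^{\pm1}$ are holomorphic and bounded, and
\begin{equation}\label{Sasym}
S(\theta)\,v_b\otimes v_{b'}=e^{-2\pi ihbb'}v_{b'}\otimes v_b+O(e^{-\Re\theta/s})\qquad(\Re\theta\to+\infty).
\end{equation}
Since $\sin\frac\pi s>0$, we have
\begin{equation}\label{order}
|S_-|\le|S_0|\le|S_+|\qquad(0\le\Im\theta\le\delta_0),
\end{equation}
and the opposite inequalities hold for $-\delta_0\le\Im\theta\le0$.

Let $S_{j,j+1}$ act on the indicated factors of $V^{\otimes k}$. Define $\mathcal C$ by $(\mathcal CF)_{b_1b_2\ldots b_k}=F_{b_2\ldots b_kb_1}$, and write $\theta_{ij}=\theta_i-\theta_j$. By \emph{the strip} we mean $0\le\Im t\le2\pi$.

We consider continuous functions $F_k$ $(k=2,4,\ldots)$ on $\R^k$ with values in the weight zero subspace of $V^{\otimes k}$. For distinct real $\theta_2,\ldots,\theta_k$, we require that $F_k$ be meromorphic in $\theta_1$ on the strip and bounded at infinity, with no singularities other than simple poles at $\theta_j+\pi i$. The equations are
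\begin{align}
F_k(\ldots,\theta_j,\theta_{j+1},\ldots)&=S_{j,j+1}(\theta_j-\theta_{j+1})F_k(\ldots,\theta_{j+1},\theta_j,\ldots),\label{F1}\\
F_k(\theta_1+2\pi i,\theta_2,\ldots,\theta_k)&=\mathcal CF_k(\theta_2,\ldots,\theta_k,\theta_1),\label{F2}\\
2\pi i\res_{\theta_1=\theta_2+\pi i}F_k&=\mathcal CS_{1,2}(\theta_{23})\cdots S_{k-2,k-1}(\theta_{2k})(F_{k-2}\otimes\mathbf c_+)\nonumber\\
&\qquad-\mathbf c_+\otimes F_{k-2},\label{F3}
\end{align}
where $F_{k-2}=F_{k-2}(\theta_3,\ldots,\theta_k)$. For $k=2$ the right side of \eqref{F3} is replaced by $-\mathbf c_-/\eta$. Up to normalization these are Smirnov's equations for the sine-Gordon field. We will not need his integral formulas.

By \eqref{F1} and \eqref{F2}, the function $U(t)=F_k(t,t_1,\ldots,t_m)$, where $m=k-1$, vanishes at each $t_j$ and solves the $q$KZ equation
\begin{equation}\label{qkz}
U(t)=S(t-t_1)\cdots S(t-t_m)\,\mathcal C^{-1}U(t+2\pi i).
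\end{equation}
Here each $S$ acts on a pair of adjacent factors. We also use \eqref{qkz} in a wider sense: $m\ge1$ and the real numbers $t_j$ are arbitrary, $U$ takes values in $\mathcal L\otimes V^{\otimes k}$ for a Hilbert space $\mathcal L$, and $\mathcal C$ is any unitary operator. The equation continues $U$ to $-\delta_0\le\Im t\le2\pi+\delta_0$.

Define
\begin{equation}\label{f}
f(\theta)=\frac{\sh\frac\theta2}{\ch\frac{\theta-\pi i}{2s}}\exp\Bigl(-\int_0^\infty\frac{dt}t\,\frac{\sh(s-1)t}{\ch t\,\sh st}\,\frac{\sin^2\frac{t(\theta-\pi i)}\pi}{\sh2t}\Bigr).
\end{equation}
It satisfies $f(\theta)=S_-(\theta)f(\theta+2\pi i)$. On the strip it has no poles, and its only zeros are simple ones at $0$ and $2\pi i$. Moreover, for some $f_\infty>0$,
\begin{equation}\label{fasym}
|f(\theta)|=f_\infty e^{h'|\Re\theta|}\bigl(1+O(e^{-|\Re\theta|/2s})\bigr).
\end{equation}
Put $\hat U=U/\prod_jf(t-t_j)$. By \eqref{order}, $\|\hat U(t)\|\ge\|\hat U(t+2\pi i)\|$ just above the real axis, and the opposite inequality holds just below it. Glue the two edges of the strip. Near the seam, $\log\|\hat U\|$ is then the maximum of two subharmonic functions. Therefore, we have

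\begin{prop}\label{sub}
On the cylinder obtained from the strip, $\log\|\hat U\|$ is subharmonic away from the poles of $\hat U$.
\end{prop}

\begin{prop}\label{max}
Let $U$ solve \eqref{qkz}, with $|t_i-t_j|\ge\delta>0$ for $i\ne j$ and $U(t_j)=0$. Suppose that its only singularities on the strip are simple poles at $t_j+\pi i$ with residues $U_j$. If $\kappa\in\R$ and $e^{\kappa t}U(t)$ is bounded at infinity, then
\[
\sup_{t\in\R}e^{\kappa t}\|U(t)\|\le C(m,\delta)\max_je^{\kappa t_j}\|U_j\| .
\]
\end{prop}

\begin{proof}
The factor $e^{\kappa t}$ only changes $\mathcal C$ by a phase, so let $\kappa=0$. Set
\[
\phi(t)=\sum_j\bigl(h'\log\ch(\Re t-t_j)-\log|f(t-t_j)|\bigr).
\]
By \eqref{fasym}, $\phi$ is bounded below, and it is bounded above at infinity and for $|\Im t-\pi|\le1$. The bounds depend only on $m$. The function $\log\|U\|+\phi$ is subharmonic off the poles and bounded above near both ends of the cylinder.

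Let $\rho=\frac12\min(\delta,1)$, and let $M$ be the supremum of $\|U\|e^\phi$ outside the discs of radius $\rho/2$ around the points $t_j+\pi i$. It is attained on one of the circles, say $|\zeta|=\rho/2$ with $\zeta=t-t_j-\pi i$. For $|\zeta|\le\rho$ the Laplacian of $\phi$ is at least $4c=h'/\ch^21$. Hence $\log\|U-U_j/\zeta\|+\phi-c|\zeta|^2$ is subharmonic there. Comparing the circles $|\zeta|=\rho/2$ and $|\zeta|=\rho$, we get
\[
M-C\|U_j\|\le e^{-3c\rho^2/4}(M+C\|U_j\|).
\]
This bounds $M$ by a multiple of $\|U_j\|$.
\end{proof}

In particular, $U=0$ if all the residues vanish. By induction on $k$, the system \eqref{F1}--\eqref{F3} has at most one solution. Its first member is
\begin{equation}\label{Ftwo}
F_2=\frac i{4\pi\eta}\,\frac{f(\theta_{12})}{\ch\frac12\theta_{12}}\,\mathbf c_- .
\end{equation}
Existence will be proved in Section 5.

\section{Unitarity of the vertex operators}

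Let $L>0$, $\ep=\pi^2/L$ and $x=e^{-\ep}$. We use the theta functions $[u]_t$ and $\{u\}_t$ of the Appendix. Note that $\{u\}_t>0$ for real $u$.

For $P\in\R$, let $\F_P$ be the Fock module with vacuum $|P\rangle$ over
\[
[\mathsf a_k,\mathsf a_{-l}]=\delta_{kl}\,k\gamma_k,\qquad \gamma_k=\frac1{2\ch\ep k\,\sh\ep rk\,\sh\ep sk}\qquad(k,l>0).
\]
We set $D=P^2/4rs+\deg$ on $\F_P$, and also regard $P$ as an operator. To a sequence $c_k$ and a number $p$ we attach the operator $\F_P\to\F_{P+p}$ given by
\[
O(u)=z^D\exp\Bigl(\sum_{k>0}\frac{c_k}k\mathsf a_{-k}\Bigr)\exp\Bigl(-\sum_{k>0}\frac{c_k}k\mathsf a_k\Bigr)z^{-D},\qquad z=x^{2u}.
\]
The data $(-\sh\ep sk,-s)$ define $\Phi^0_+$, and $(\sh\ep rk,r)$ define $\Psi^0_+$. Multiplying $c_k$ by $-2\ch\ep k$ and $p$ by $-2$, we obtain the screening currents $\Xi$ and $\Xi'$, respectively. With $w=x^{2(v-u)}$, define on $\F_P$
\begin{align*}
\Phi^0_-(u)&=\oint\frac{dw}{2\pi iw}\,\Phi^0_+(u)\Xi(v)\frac{\{v-u+\frac12-P\}_r}{[v-u-\frac12]_r},\\
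\Psi^0_-(u)&=\oint\frac{dw}{2\pi iw}\,\Psi^0_+(u)\Xi'(v)\frac{\{v-u-\frac12+P\}_s}{[v-u+\frac12]_s}.
\end{align*}
At $u=0$, up to real constants, the integrands are the normal ordered oscillator parts multiplied by
\begin{equation}\label{K}
K_P(w)=\frac{\sum_{j\in\Z}x^{(P+s/2-rj)^2/r}w^j}{(xw;x^{2r})_\infty(x/w;x^{2r})_\infty},\quad
K'_P(w)=\frac{\sum_{j\in\Z}x^{(P-r/2+sj)^2/s}w^j}{(w/x;x^{2s})_\infty(1/xw;x^{2s})_\infty}.
\end{equation}
In both cases the zeros of the first factor of the denominator lie outside the contour, and those of the second lie inside.

Let $J_P,J'_P$ be the vacuum matrix elements of $\Phi^0_-(0),\Psi^0_-(0)$ on $\F_P$. We have $K_{P+r}=wK_P$, $K'_{P-s}=wK'_P$ and
\begin{align*}
(1-x^{2r-1}w)K_P(x^{2r}w)&=-x^{2P+2s}(1-xw)K_P(w),\\
(1-x^{2s+1}w)K'_P(x^{2s}w)&=-x^{2r-2P}(1-w/x)K'_P(w).
\end{align*}
Integrating these, we find
\begin{equation}\label{J}
\frac{J_P}{J_{P+r}}=\lambda(P),\qquad\frac{J'_{P-s}}{J'_P}=\lambda(-P),\qquad\lambda(P)=\frac{\ch\ep(P+r)}{\ch\ep(P+s)} .
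\end{equation}
If $J_P$ or $J'_P$ vanished, this recursion would make all the moments of the kernel vanish, which is impossible. So $J_P$ and $J'_P$ are real, continuous and of constant sign. With positive constants $k_1,k_2$ to be chosen, put
\[
\phi_P=k_1\Bigl(\frac{J_P^2}{\{P\}_r\{P+s\}_r}\Bigr)^{1/4},\qquad
\psi_P=k_2\Bigl(\frac{J_P^{\prime2}}{\{P\}_s\{P-r\}_s}\Bigr)^{1/4}.
\]
We normalize the operators by
\begin{align*}
\Phi_+|_{\F_{P+s}}&=\phi_P\Phi^0_+,&\Phi_-|_{\F_P}&=\phi_P\Phi^0_-/J_P,\\
\Psi_+|_{\F_{P-r}}&=\psi_P\Psi^0_+,&\Psi_-|_{\F_P}&=\psi_P\Psi^0_-/J'_P .
\end{align*}
Thus $\Phi_a$ shifts $P$ by $-as$, and $\Psi_b$ shifts it by $br$. We also set
\[
\Phi^*_a(u)=\{P\}_r^{-1/2}\Phi_{-a}(u-1)\{P\}_r^{1/2},\qquad
\Psi^*_b(u)=\{P\}_s^{1/2}\Psi_{-b}(u-1)\{P\}_s^{-1/2}.
\]

Matrix elements of products are defined by their series for $\Re u_1\ll\Re u_2\ll\cdots$ and then continued analytically. By the integral formulas they are meromorphic, with poles on hyperplanes $u_i-u_j=\mathrm{const}$. We write $\bPsi(u_1,\ldots,u_k)$ for the vector in $V^{\otimes k}$ with components $\Psi_{b_1}(u_1)\cdots\Psi_{b_k}(u_k)$, and define $\bPhi$ similarly.

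Let $R_t(u)$ fix $v_b\otimes v_b$ and act on the basis $v_-\otimes v_+,\,v_+\otimes v_-$ by
\begin{equation}\label{Rt}
\frac1{[1+u]_t\{P\}_t}\begin{pmatrix}[1]_t\{P-u\}_t&-[u]_t\sqrt{\{P+1\}_t\{P-1\}_t}\\-[u]_t\sqrt{\{P+1\}_t\{P-1\}_t}&[1]_t\{P+u\}_t\end{pmatrix}.
\end{equation}
These are the SOS weights. They satisfy the face Yang-Baxter equation and $R_t(u)R_t(-u)=1$. Hence they are unitary for imaginary $u$.

\begin{prop}[\cite{LP,MW,LaP,La}]\label{rel}
On $\F_P$ we have, with $u=u_1-u_2$,
\begin{align}
\bPhi(u_1,u_2)&=w_0(u)R_r(-u)\bPhi(u_2,u_1),\label{PP}\\
\bPsi(u_1,u_2)&=s_0(u)R_s(u)\bPsi(u_2,u_1),\label{SS}\\
\Phi_a(u_1)\Psi_b(u_2)&=ab\,\frac{[\frac12+u]_2}{[\frac12-u]_2}\,\Psi_b(u_2)\Phi_a(u_1),\label{PS}
\end{align}
where $w_0,s_0$ are the exchange factors of the exponentials $\Phi^0_+,\Psi^0_+$. For nonzero constants $C_1,C_2$ independent of $P$,
\begin{equation}\label{inv}
\sum_a\Phi^*_a(u)\Phi_a(u)=C_1,\qquad\Psi^*_{b'}(u_1)\Psi_b(u_2)=\frac{C_2\,\delta_{bb'}}{u_2-u_1}+O(1).
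\end{equation}
Apart from this pole and its translates by $\pi i/\ep$, a product $O(u_1)O'(u_2)$ of two of the operators $\Phi_a,\Psi_b$ is regular for $\Re u_1\le\Re u_2$.
\end{prop}

In the cited papers $P=rm-sn$ with heights $m,n\in\Z+\delta$, and the weights contain $[\,\cdot\,]$ in place of $\{\,\cdot\,\}$. The identities are analytic in $\delta$. Our form results from the shift of $\delta$ by $\pi i/2\ep$, after removing exponential prefactors and the signs $(-1)^{m-n}$. The Appendix shows how to check the weights directly. The factors $\phi_P,\psi_P$ do not disturb \eqref{PS}, because \eqref{J} gives $J_{P+r-s}J'_{P+r}=J'_{P+r-s}J_{P-s}$.

At a generic point of a hyperplane $u_i-u_j=\mathrm{const}$, the exchange relations make the two operators adjacent. Therefore, longer products have only the poles that occur for two operators.

\begin{thm}\label{unitary}
There are positive definite Hermitian forms on the $\F_P$, continuous in $P$ and with orthogonal homogeneous components, such that
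\[
\Phi_a(u)^\dagger=\Phi^*_a(-\bar u),\qquad\Psi_b(u)^\dagger=\Psi^*_b(-\bar u).
\]
The constants $C_1$ and $C_2$ are positive.
\end{thm}

\begin{proof}
Let $\tilde O(z)$ be $O(u)$ divided by its vacuum matrix element. It is a Laurent series in $z$. Let $g=g_{\Psi\Psi}$ and $g'=g_{\Phi\Psi}$ be the contractions given in the Appendix, and put $w=z_2/z_1$. By \eqref{SS}, \eqref{PS} and \eqref{J}, on $\F_P$
\begin{equation}\label{formal}
\begin{split}
g(w)^{-1}\tilde\Psi_b(z_1)\tilde\Psi_b(z_2)&=g(1/w)^{-1}\tilde\Psi_b(z_2)\tilde\Psi_b(z_1),\\
g'(w)^{-1}\tilde\Phi_a(z_1)\tilde\Psi_b(z_2)&=\Lambda\,g'(1/w)^{-1}\tilde\Psi_b(z_2)\tilde\Phi_a(z_1).
\end{split}
\end{equation}
Here $\Lambda=1$ if $a=b$, and $\Lambda=-\lambda(bP)w$ if $a=-b$. The left sides are holomorphic for $0<|w|\le1$. Indeed, the only zero of $g$ or $g'$ there is the simple zero of $g$ at $w=1$, and $\Psi_b(u)\Psi_b(u)=0$ because $s_0(0)=-1$. Likewise the right sides are holomorphic for $1\le|w|<\infty$. So the matrix elements are Laurent polynomials, and \eqref{formal} holds for formal series.

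We claim that \eqref{formal} determines all vacuum matrix elements of products of several $\tilde\Psi_b$, with fixed $b$, and at most one $\tilde\Phi_a$. Move $\tilde\Phi_a(z_0)$ to the left, and divide by all the factors $g,g'$. The result $\Pi_k(P)$ is symmetric in the arguments $z_1,\ldots,z_k$ of the $\tilde\Psi_b$. Move $\tilde\Psi_b(z_k)$ to the right end, and then to the left end. If $\tilde\Phi_a$ is absent or $a=b$, this shows that $\Pi_k$ is a power series both in $z_k$ and in $z_k^{-1}$, so that $\Pi_k=1$. If $a=-b$, it shows that
\[
\Pi_k(P)=\Pi_{k-1}(P+br)-\lambda\bigl(bP+(k-1)r\bigr)\frac{z_k}{z_0}\,\Pi_{k-1}(P).
\]
This proves the claim. It also shows that these matrix elements are invariant under $(a,b,P)\mapsto(-a,-b,-P)$.

Monomials in the coefficients of $\tilde\Psi_+$, applied to the vectors $|P-kr\rangle$, span $\F_P$. This is because every $c_l$ is nonzero and the power sums are algebraically independent. The same holds for dual vectors, and for $\tilde\Phi_+$. By the claim, the pairing matrix between monomials and dual monomials in $\tilde\Psi_-$ on $\F_{-P}$ is the same as that for $\tilde\Psi_+$ on $\F_P$. Its rank in each degree is the dimension of the Fock module in that degree, so the monomials in $\tilde\Psi_-$ span as well. Sending each monomial to its counterpart therefore defines a graded isomorphism $\mathcal R:\F_P\to\F_{-P}$. It is continuous in $P$ and satisfies
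\[
\mathcal R\tilde\Psi_+=\tilde\Psi_-\mathcal R,\qquad\mathcal R\tilde\Phi_\pm=\tilde\Phi_\mp\mathcal R .
\]
Since $\mathcal R^2$ fixes the vacua and commutes with $\tilde\Phi_+$, it is the identity. Hence also $\mathcal R\tilde\Psi_-=\tilde\Psi_+\mathcal R$.

Let $(\ ,\ )_0$ be the sesquilinear pairing of $\F_{-P}$ with $\F_P$ in which the vacua pair to $1$ and $\mathsf a_k$ is adjoint to $-\mathsf a_{-k}$. Each $\tilde O(z)$ is then adjoint to $\tilde O(1/\bar z)$. For the screened operators this follows from $K_P(1/w)=K_{-P-s}(w)$ and $K'_P(1/w)=K'_{r-P}(w)$. Therefore $(\varphi,\varphi')=(\mathcal R\varphi,\varphi')_0$ is a non-degenerate form on $\F_P$, and $\tilde O_\pm(z)$ is adjoint to $\tilde O_\mp(1/\bar z)$. This property and the normalization determine the forms uniquely, so they are Hermitian.

By continuity, the signature in each degree does not depend on $P$. Let $P\to+\infty$ along $s\Z$. On the modules $\F_{-P+kr}$ the kernel $K'$ acquires a large power of $w$, so the residue at $w=x^{-1}$ dominates. Thus $\tilde\Psi_-$ tends to the exponential obtained from $\tilde\Psi_+$ by $\mathsf a_{\mp k}\mapsto-x^{\mp2k}\mathsf a_{\mp k}$. Consequently $\mathcal R$ tends to the substitution $\mathsf a_{-k}\mapsto-x^{-2k}\mathsf a_{-k}$. Since $\gamma_k>0$, the limiting form is positive definite. Hence all the forms are.

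By our normalization, $O_\pm(u)$ is adjoint to $O_\mp(-\bar u)$. The required form is
\[
\bigl(\varphi,\;x^{2D}\{P\}_r^{1/2}\{P\}_s^{-1/2}\varphi'\bigr).
\]
The vacuum matrix elements of the products in \eqref{inv} are now series with non-negative coefficients. This gives $C_1,C_2>0$.
\end{proof}

We choose $k_1,k_2$ so that $C_1=1$ and $C_2=1/2\pi^2$.

\section{Completeness in the elliptic model}

From now on the argument of an operator is the rapidity $\theta$, where $u=i\theta/\pi$. Then $z=e^{-2\pi i\theta/L}$, and
\begin{equation}\label{pole}
x^{4D}O(\theta+2\pi i)=O(\theta)x^{4D},\qquad
\Psi^*_{b'}(\theta')\Psi_b(\theta)=\frac{-\delta_{bb'}}{2\pi i(\theta'-\theta)}+O(1).
\end{equation}

Fix a coset $\mu\in\R/2s\Z$. Let $\HH$ be the Hilbert direct sum of the $\F_{P+lr}$ over $P\in\mu$ and $l\in\Z$. Let $\HH_l$ and $\HH^P$ be the partial sums with fixed $l$ and with fixed $P$. Set
\[
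\varrho=c\,\{P\}_r\,x^{4D},\qquad\omega_\mu(X)=\tr_{\HH_0}(\varrho X),\qquad Q=-P/s .
\]
Let $\omega$ be the average of $\omega_\mu$ over $\mu$, and fix $c$ by $\omega(1)=1$. The weight of $P$ is Gaussian up to the factor $\{P\}_r=1+O(e^{-L/r})$. By Poisson summation, as $L\to\infty$,
\begin{equation}\label{gauss}
\omega_\mu(1)\to1,\qquad\omega_\mu(Q)\to0,\qquad\frac{\omega_\mu(Q^2)}L\to\frac1{2\pi^2\eta}
\end{equation}
uniformly in $\mu$.

Let $\K_\mu$ be the Hilbert space of matrices $X:\HH_0\to\HH$ which preserve each $\HH^P$ and satisfy $\omega_\mu(X^\dagger X)<\infty$. We call $X$ \emph{neutral} if it maps into $\HH_0$.

For real $\theta_j$, the traces $\omega_\mu(\bPsi)$ and $\omega_\mu(Q\bPsi)$, summed degree by degree, converge absolutely and uniformly. To see this, take for each screening contour the unit circle together with small loops around the points $x^{\pm1}z_j$. By \eqref{trace}, $\tr(y^{\deg}\bPsi)$ is holomorphic for $|y|<x^2$, and we need only $y=x^4$. The growth in $P$ is at most exponential, and is absorbed by the Gaussian weight.

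For real $\xi$, the map $\bPhi(\xi):\F_P\to\F_{P-s}\oplus\F_{P+s}$ is an isometry by \eqref{inv}. The same relation and \eqref{pole} give $\sum_a\Phi_a\varrho\,\Phi_a^\dagger=\varrho$. Hence
\[
T_\xi X=\sum_a\Phi_a(\xi)^\dagger X\Phi_a(\xi)
\]
satisfies $\omega_\mu(T_\xi X)=\omega_{\mu+s}(X)$. Since $(T_\xi X)^\dagger T_\xi X\le T_\xi(X^\dagger X)$, it extends to a contraction from the neutral part of $\K_{\mu+s}$ to that of $\K_\mu$. Put
\[
\tau_L(\theta)=i\,\frac{[\frac12-\frac{i\theta}\pi]_2}{[\frac12+\frac{i\theta}\pi]_2}
=i\exp\Bigl(-i\int_0^\theta\sum_{l\in\Z}\frac{dt}{\ch(t+lL)}\Bigr),\quad
B_L(\xi)=\prod_{j=1}^k\tau_L(\theta_j-\xi).
\]
By \eqref{PS} and \eqref{inv}, the neutral components of $\bPsi$ satisfy
\begin{equation}\label{T}
T_\xi\bPsi(\theta_1,\ldots,\theta_k)=B_L(\xi)^{-1}\bPsi(\theta_1,\ldots,\theta_k)\qquad(\theta_j\in\R).
\end{equation}
The double series on the left converges absolutely, because $\Phi_{a'}(\xi')\bPsi\Phi_a(\xi)$ is regular for $\Im\xi'\ge0\ge\Im\xi$.

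On $\HH_l$, the shift $\theta\to\theta+L$ multiplies $\Psi_b(\theta)$ by a constant phase. A test function is a function $e$ on $\R^k$, with values in the dual of $V^{\otimes k}$, whose components have the opposite phases. We put $\Psi[e]=\int_{[0,L]^k}e\cdot\bPsi\,d\theta$. The relation \eqref{SS} defines a unitary action of the symmetric group on square integrable test functions, and this action leaves $\Psi[e]$ unchanged. Let $\mathcal E_k$ be the space of invariants.

\begin{thm}\label{complete}
The map $(e_k)\mapsto\sum_k\bigl(k!\,\omega_\mu(1)\bigr)^{-1/2}\Psi[e_k]$ is a unitary isomorphism from the Fock space $\bigoplus_{k\ge0}\mathcal E_k$ onto $\K_\mu$.
\end{thm}

\begin{proof}
A \emph{mode} is an operator $Y=\int_0^Le(\theta)\Psi_b(\theta)d\theta$ from one $\HH_l$ to $\HH_{l+b}$, where $e$ is a multiple of an exponential with the right phase. It shifts $D$ by a constant, and $Y^\dagger$ is again a mode. A \emph{word} is a product of modes.

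Let $e'\in\mathcal E_k$ be smooth. In the product $Y^\dagger\Psi[e']$, the variable of $Y^\dagger$ runs along a line far above the real axis. Move this line down to the axis. By \eqref{pole} and the symmetry of $e'$, the residues add up to
\[
k\,\Psi\Bigl[\int_0^L\overline{e(\theta)}\,e'_{b}(\theta,\,\cdot\,)\,d\theta\Bigr],
\]
and the remaining integral is a term with $k+1$ variables. Let $a^*(Y)$ be the creation operator $e'\mapsto\sqrt{k+1}\operatorname{Sym}(e\otimes e')$, and let $a(Y)$ be its adjoint. We have shown that left multiplication by $Y$ corresponds to the operator $a^*(Y)+a(Y^\dagger)$ on the Fock space. In particular, a word $W$ of length $k$ equals $\Psi[e_1\otimes\cdots\otimes e_k]$ plus terms with fewer variables. Applying this to $W^\dagger W$, we see that $W\in\K_\mu$.

For a neutral word we have $\omega_\mu(T_0^2W)=\omega_\mu(W)$. By \eqref{T} and induction on $k$, this gives $(B_L(0)^{-2}-1)\,\omega_\mu(\bPsi)=0$. So $\omega_\mu(\bPsi)=0$ for $k\ge1$. Hence, on words, $\omega_\mu/\omega_\mu(1)$ is the Fock vacuum expectation. The words of length at most $k$ are dense in $\bigoplus_{j\le k}\mathcal E_j$. Therefore our map is an isometry onto the closed span $\K'$ of the words.

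Let $Y$ be a mode. The operator $Y^\dagger Y$ preserves the homogeneous components, which are finite dimensional. So it is diagonalizable, with eigenprojections $\pi_\lambda$. In the Fock space we have $\|(Y^\dagger Y)^jW\|\le C_WC_Y^j\,j!$. Thus left multiplication by $\exp(itY^\dagger Y)$ preserves $\K'$, and so does left multiplication by $\pi_\lambda$. The same holds for the bounded operator $Y\pi_\lambda$, since it is the product of an eigenprojection of $YY^\dagger$ with $Y$. Let $\mathcal M$ be the von Neumann algebra on $\HH$ generated by all $Y\pi_\lambda$ and by the projections onto the $\HH_l$. Then $\mathcal M\K'\subset\K'$. It suffices to show that the commutant of $\mathcal M$ consists of the operators which are scalar on each $\HH^P$. For then $\mathcal M$ contains every bounded operator preserving the $\HH^P$, and $\K'=\K_\mu$.

By the spanning properties in the proof of Theorem \ref{unitary}, the algebraic sum $\bigoplus_l\F_{P+lr}$ is an irreducible graded module over the modes. The commutant is stable under conjugation by $e^{itD}$, so it is generated by elements $Z$ which shift $D$ by a constant $\nu$. The eigenspaces of $D$ on $\HH_l$ are finite dimensional. Hence such a $Z$ preserves the algebraic direct sum and commutes with the modes there. A nonzero block $\HH^P\to\HH^{P'}$ of $Z$ is an isomorphism of modules. Comparing the lowest eigenvalues of $D$, we get
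\[
(P'+lr)^2-(P+lr)^2=4rs\,\nu\qquad\text{for all }l .
\]
So $P'=P$ and $\nu=0$, and the block is a scalar by Schur's lemma.
\end{proof}

For a family $X=(X_\mu)$ of neutral elements, write $\|X\|^2=\omega(X^\dagger X)$ and $X_k^\mu(\theta)=\omega_\mu(X^\dagger\bPsi(\theta_1,\ldots,\theta_k))$. Theorem \ref{complete} and \eqref{T} give
\begin{equation}\label{pars}
\omega_\mu(X^\dagger X)=\frac1{\omega_\mu(1)}\sum_{k\ \mathrm{even}}\frac1{k!}\int_{[0,L]^k}\|X^\mu_k\|^2d\theta,\qquad(T_\xi X)^\mu_k=B_L(\xi)X_k^{\mu+s}.
\end{equation}
Thus the $T_\xi$ are commuting unitary operators. We let real symmetric $L$-periodic functions of the rapidities act by multiplication on the $X_k$. They commute with $T_\xi$.

The equality $\|T_\xi X\|=\|X\|$ means that $(1-\bPhi\bPhi^\dagger)X\bPhi=0$ for all bounded neutral $X$. Since both components $\Phi_\pm$ are nonzero, the isometry $\bPhi(\xi)$ is unitary.

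Now set $F^\mu_{k,L}=\omega_\mu(Q\bPsi)$. It is invariant under a common translation of the rapidities. Let $Y$ be a mode of $\Psi_b$ with test function $e$, and let $Y^+$ be the mode with test function $e(\theta+2\pi i)$. We have $QY=Y(Q-b/\eta)$. By \eqref{pole} and the cyclicity of the trace, every component $X$ of $\bPsi(\theta_2,\ldots,\theta_k)$ satisfies
\[
\omega_\mu(QYX)=\omega_{\mu-br}\bigl((Q-b/\eta)XY^+\bigr).
\]
Move the contours of $Y$ and $Y^+$ to the real axis, and use $\omega_\mu(\bPsi)=0$. The result identifies the Fourier coefficients of two functions on the edges of the strip, up to the contributions of simple poles at $\theta_j+\pi i$. Therefore, we have

\begin{prop}\label{ell}
For $k\ge2$, the function $F^\mu_{k,L}$ is meromorphic in $\theta_1$ on the strip, with simple poles at $\theta_j+\pi i+L\Z$ only. It satisfies \eqref{F1}--\eqref{F3} with the following changes. The matrix $S$ is replaced by $s_0R_s$, and $\mathcal C$ is composed with the shift $\mu\to\mu-b_1r$. The entries of $\mathbf c_\pm$ are multiplied by factors which tend to $1$ uniformly as $L\to\infty$.
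\end{prop}

For $k=2$ the last assertion uses \eqref{gauss}.

\section{The spinon expansion}

In this section the constants are independent of large $L$. We set $\sigma(\xi)=T_\xi Q-Q=\bPhi(\xi)^\dagger\sigma^z\bPhi(\xi)$.

\begin{prop}\label{limitF}
The system \eqref{F1}--\eqref{F3} has a solution $F_k$, and $F_{k,L}\to F_k$ in $L^2(d\mu)$, locally uniformly in $\theta$. The $F_k$ are translation invariant, and $\partial_{\theta_j}^mF_k$ is bounded on $\R^k$ for all $j$ and all $m\ge0$.
\end{prop}

\begin{proof}
By the formulas in the Appendix, $(s_0R_s)^{\pm1}$ is uniformly bounded for $|\Im\theta|\le\delta_0$, and it converges to $S^{\pm1}$ locally uniformly in $\theta$ and uniformly in $P$. By \eqref{gauss}, \eqref{pars} and translation invariance, the integral of $\|F_{k,L}\|^2$ over any unit cube is bounded. Here and below the norm includes the mean over $\mu$.

Assume that $F_{k-2,L}$ is bounded. Then so are the residues of $F_{k,L}$. Apply Cauchy's formula on the strip with the kernel $e^{-(t-\theta_1)^2}/(t-\theta_1)$. It bounds $\|F_{k,L}\|^2$ on the lines $\Im\theta_1=\delta_0$ and $\Im\theta_1=2\pi-\delta_0$ by
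\[
C+C\int_\R e^{-|t-\Re\theta_1|}\|F_{k,L}(t,\theta_2,\ldots,\theta_k)\|^2dt .
\]
The $q$KZ equation transfers this bound to $\Im\theta_1=-\delta_0$, and Cauchy's formula extends it to $|\Im\theta_1|\le\delta_0/2$. Using \eqref{F1}, apply the bound to each variable in turn. We find that $F_{k,L}$ is uniformly bounded on $\R^k$. It is then uniformly bounded for $\theta_1$ in the strip away from the poles, and its derivatives in each real variable are uniformly bounded too.

Take any sequence $L\to\infty$ and a free ultrafilter on it. Let $\mathcal L$ be the Hilbert space of bounded sequences in $L^2(d\mu)$, modulo those whose norms tend to zero along the ultrafilter. By our bounds and Proposition \ref{ell}, the $F_{k,L}$ define an $\mathcal L\otimes V^{\otimes k}$-valued solution of \eqref{F1}--\eqref{F3}, with $\mathcal C$ composed with the unitary shift of $\mu$. Its average over $\mu$ solves the original system, and hence also the shifted one. By Proposition \ref{max} these two solutions coincide, and they do not depend on the choices made.
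\end{proof}

For a weight preserving matrix $M$ on $V^{\otimes n}$, whose entries may depend on $P$, put $[M]=\bPhi(0,\ldots,0)^\dagger M\bPhi(0,\ldots,0)$. Since $\bPhi(0)$ is unitary,
\[
[M][M']=[MM'],\quad[1\otimes M]=[M],\quad[M\otimes1]=T_0[M],\quad\|[M]\|\le\sup_P\|M\| .
\]
Let $\mathcal U$ be the product of $\sigma^z$ over every second site.

\begin{prop}\label{limitM}
If $M_L\to M$ uniformly in $P$ and $M$ is constant, then $\omega([M_L])\to\langle\mathcal UM\mathcal U\rangle$.
\end{prop}

\begin{proof}
It suffices to take $M_L=E_{a'_1a_1}\otimes\cdots\otimes E_{a'_na_n}$. The screening variables of the product are then ordered as in \eqref{JM}. Shift them by $\frac12$, and call them $v_l=i\alpha_l/\pi$, where $\alpha_l=\lambda_l+\pi ie_l/2$ and $|\lambda_l|\le L/2$. By \eqref{trace} and \eqref{pairs}, the trace is a factor independent of $a,a'$ times
\[
\int d\lambda\;\Theta(v)\prod_le_l\frac{(-[v_l+e_l]_r)^{j_l-1}[v_l]_r^{n-j_l}}{[v_l]_1^n}\prod_{l<l'}\frac{[v_{l'}-v_l]_1}{[1-v_{l'}+v_l]_r},
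\]
where
\[
\Theta(v)=\frac{\int x^{(P+s\sum v_l)^2/rs}\,\Theta_0(P,v)\,dP}{\int x^{P^2/rs}dP}.
\]
Here $\Theta_0$ is a product of factors $\{v_l-P+m\}_r$ and of powers of $\{P+m\}_r$, with $m\in\Z$. It is bounded, and for fixed $v$ it tends to $1$ uniformly in $P$. So $\Theta\to1$. Up to a constant, the integrand tends to that of \eqref{JM} multiplied by $\prod_l(-1)^{j_l-1}$, and this sign accounts for $\mathcal U$.

The modulus of the integrand is at most
\[
C\exp\Bigl(\eta\Bigl[\frac1L\Bigl(\sum_l\lambda_l\Bigr)^2+\sum_{l<l'}|\lambda_l-\lambda_{l'}|-n\sum_l|\lambda_l|\Bigr]-\frac1r\sum_l|\lambda_l|\Bigr).
\]
Let $m(t)$ be the number of $l$ for which $t$ lies between $0$ and $\lambda_l$. The square bracket is at most $L^{-1}(\int m)^2-\int m^2\le0$. So dominated convergence applies. The common factor is fixed by $\omega(1)=1$.
\end{proof}

For a unit interval $I$ of the circle $\R/L\Z$, let $N_I$ be the number of rapidities in $I$. Let $\mathbf 1_I$ be the indicator function of $N_I\ge1$. Put $E_L(\xi)=\sum_j\sum_{l\in\Z}1/\ch(\theta_j-\xi+lL)$, $E_L=E_L(0)$, and $v_F=2r\sin\frac\pi r$.

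\begin{prop}\label{tight}
With $d$ the distance on the circle, we have for all $j\ge1$
\[
\|E_L^jQ\|+\|N_I^jQ\|\le C_j,\quad\|\mathbf 1_I\sigma(\xi)\|\le Ce^{-d(I,\xi)/r},\quad\|\mathbf 1_I\mathbf 1_{I'}Q\|\le Ce^{-d(I,I')/r}.
\]
\end{prop}

\begin{proof}
Both $\sigma(\xi)$ and $T_\xi[M]$ have the form
\[
\bPhi(0,\ldots,0,\xi)^\dagger M_0\,\bPhi(0,\ldots,0,\xi).
\]
After adding two factors on the left, we may assume that $M_0$ acts trivially on the first two. Move $\xi$ to the first place by \eqref{PP}. This conjugates $M_0$ by a product of matrices $R_r(i\xi/\pi)$, each equal to $1$ at $\xi=0$. The result is $M_0+\xi M_1+O(\xi^2)$, where $M_1$ still acts trivially on the first factor. So $\bPhi(\xi)$ cancels from the first two terms, and the derivative at $\xi=0$ exists in norm and equals $[M_1]$. By \eqref{Rt}, if $M_0$ converges to a constant matrix as $L\to\infty$, then
\begin{equation}\label{ham}
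M_1\to-\frac i{v_F}\bigl[\mathcal U\mathcal H\mathcal U,\lim M_0\bigr].
\end{equation}
On the other hand, by \eqref{T}, if $T_\xi X$ is differentiable at $\xi=0$, then $E_LX$ has finite norm and the derivative is $-iT_0E_LX$. Starting from $X=Q$ and iterating, we bound $E_L^jQ$. The bound for $N_I$ follows from $N_{[0,1]}\le CE_L$ and translation invariance.

Next, by \eqref{PP},
\begin{align*}
\|(T_{\xi'}-1)\sigma(\xi)\|&=\|\bPhi(\xi,\xi')^\dagger(\sigma^z\otimes1)\bPhi(\xi,\xi')-\bPhi(\xi',\xi)^\dagger(1\otimes\sigma^z)\bPhi(\xi',\xi)\|\\
&\le Ce^{-d(\xi,\xi')/r},
\end{align*}
because only the diagonal entries of \eqref{Rt} contribute. The argument of $B_L(\xi)^2$ has derivative $2E_L(\xi)$, and $|E_L'|\le E_L$. If $N_I\ge1$, this derivative is bounded below on $I$ and varies there by a bounded factor. Hence $\int_I|B_L(\xi)^2-1|^2d\xi\ge c>0$. Since $T_\xi^2$ is multiplication by $B_L(\xi)^2$, we get
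\[
\|\mathbf 1_IX\|^2\le C\int_I\|(T_\xi-1)X\|^2d\xi .
\]
Taking $X=\sigma(\xi)$ and then $X=\mathbf 1_{I'}Q$, we obtain the last two bounds.
\end{proof}

For a symmetric function $\varphi$ of the rapidities, define
\[
\nu[\varphi]=\sum_{k=2,4,\ldots}\frac1{k!}\int_{\R^k}\|F_k\|^2\,\varphi\;d\theta_1\cdots d\theta_k .
\]
If $\varphi$ is translation invariant, let $\bar\nu[\varphi]$ be the same sum with the integration over $\theta_1$ omitted. Let $N=k$ be the number of rapidities, let $\ell=\max_{i,j}|\theta_{ij}|$, and set
\[
B=\prod_j\tanh\Bigl(\frac{\theta_j}2+\frac{\pi i}4\Bigr),\qquad E=\sum_j\frac1{\ch\theta_j}.
\]

\begin{thm}\label{expansion}
For $0<\Delta<1$, $n\in\Z$ and $t\in\R$,
\begin{equation}\label{exp}
\bigl\langle\sigma^z_0\;e^{it\mathcal H}\sigma^z_ne^{-it\mathcal H}\bigr\rangle=\nu\bigl[\,|1-B|^2B^ne^{itv_FE}\,\bigr],
\end{equation}
and the series converges absolutely. Moreover,
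\begin{equation}\label{sum}
\bar\nu[1]=\frac1{2\pi^2\eta},\qquad\bar\nu\bigl[(N+\ell)^j\bigr]<\infty\quad\text{for all }j .
\end{equation}
\end{thm}

\begin{proof}
Let $I=[0,1]$ and $\sigma=\sigma(0)$. Consider the configurations with at most $K$ rapidities, all lying in $[-R,R]$. On this set Proposition \ref{limitF} gives uniform convergence. Outside it, by Proposition \ref{tight}, the vectors $\sigma$ and $\mathbf 1_IQ$ have norm at most $C(e^{-R/r}+R/K)$. Also $\|E_L^j\sigma\|$ is bounded for every $j$. So we can pass to the limit in \eqref{pars}, and we find
\[
\omega\bigl(\sigma\cdot T_0^{-n}E_L^j\sigma\bigr)\to\nu\bigl[|1-B|^2B^nE^j\bigr].
\]
Applying a large power of $T_0$ to both factors, we can write the left side as $\omega([M_L])$. By \eqref{ham} and Proposition \ref{limitM}, it tends to $v_F^{-j}\langle\sigma^z_0\,(\operatorname{ad}\mathcal H)^j\sigma^z_n\rangle$. Since $\|(\operatorname{ad}\mathcal H)^j\sigma^z_n\|\le C^jj!$, both sides of \eqref{exp} are analytic near the real $t$-axis. They have the same Taylor series at $t=0$, so they are equal.

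By translation invariance, \eqref{pars} and \eqref{gauss},
\[
\|(N_I/N)^{1/2}Q\|^2=\frac1L\|\mathbf 1_{N>0}Q\|^2\to\frac1{2\pi^2\eta}.
\]
The left side tends to $\nu[N_I/N]=\bar\nu[1]$. Finally, by Fatou's lemma, $\nu[N_{I'}^j]\le C_j$ and $\nu[\mathbf 1_I\mathbf 1_{I'}]\le Ce^{-2d(I,I')/r}$. Write $N=\sum_{I'}N_{I'}$, where $I'$ runs over the intervals $[m,m+1]$ with $m\in\Z$. The inequalities of Minkowski and Schwarz give $\nu[\mathbf 1_I(N+\ell)^j]<\infty$, which implies the last assertion.
\end{proof}

In the sine-Gordon model, the first equality in \eqref{sum} is the sum rule which expresses the canonical commutation relation of the field.

\section{Asymptotics of the form factors}

We begin with a lemma on difference equations. Here a \emph{half-strip} is a set of the form $\Re t>t_0$, $-\delta<\Im t<2\pi+\delta$.

\begin{lem}\label{cauchy}
Let $U$ be bounded and holomorphic in a half-strip. Suppose that, for $|\Im t|<\delta$,
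\[
U(t+2\pi i)=e^{-2\pi i\kappa}U(t)+O(e^{-c\Re t}),\qquad0\le\kappa<1,\quad c>0,\quad c\ne\kappa .
\]
If $\kappa>0$, then $U=O(e^{-\min(\kappa,c)\Re t})$ in every narrower half-strip. If $\kappa=0$, then $U$ has a limit as $t\to+\infty$.
\end{lem}

\begin{proof}
Write $U(t)$ by Cauchy's formula with the kernel $e^{\kappa(t'-t)}/(e^{t'-t}-1)$, integrating over the boundary of a semi-infinite rectangle of height $2\pi$. On the two horizontal sides only the error term survives. The kernel decays as $e^{-(1-\kappa)|t'-t|}$ to the right of $t$ and as $e^{-\kappa|t'-t|}$ to the left. This gives the estimate. For $\kappa=0$ use dominated convergence.
\end{proof}

Let $U(t)=F_k(t,\theta_2,\ldots,\theta_k)$. Since $F_k$ has weight zero, \eqref{qkz} and \eqref{Sasym} give
\[
U(t+2\pi i)=\bigl(e^{-2\pi ih}+O(e^{-\Re t/s})\bigr)U(t).
\]
Applying Lemma \ref{cauchy} finitely many times, we see that $e^{ht}U(t)$ is bounded at infinity.

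\begin{prop}\label{gap}
Suppose that $|\theta_{ij}|\ge\delta$ for $i\ne j$. Suppose also that an interval of length $g$ contains no rapidity and has an odd number of them on each side. Then $\|F_k\|\le C(k,\delta)e^{-hg}$.
\end{prop}

\begin{proof}
We use induction on $k$. By \eqref{F1}, $\|F_k\|$ is symmetric, so let $\theta_1$ be the largest rapidity. Proposition \ref{max} with $\kappa=h$ gives
\[
\|F_k\|\le C\max_{j\ge2}e^{-h\theta_{1j}}\|U_j\|,
\]
where $U_j$ is the residue at $\theta_j+\pi i$. If $\theta_j$ is to the left of the interval, then $\theta_{1j}\ge g$ and $U_j$ is bounded. If it is to the right, removing $\theta_1$ and $\theta_j$ leaves an odd number on each side. Then $\|U_j\|\le Ce^{-hg}$ by \eqref{F3}.
\end{proof}

The constant here is not controlled. We will replace it by a quantity which is summable over $k$. Let $k,k'$ be odd, $\alpha\in\R^k$, $\alpha'\in\R^{k'}$, $N=k+k'$ and $c=1/2s$. Define $p,p'$ by
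\begin{equation}\label{pp}
e^{-cp}=\sum_ie^{-c\alpha_i},\qquad e^{cp'}=\sum_je^{c\alpha'_j}.
\end{equation}
We call $(\alpha,\alpha')$ a \emph{shape} if $p=p'=0$. A general pair is obtained from a unique shape by translating the two groups. Accordingly, we write the measure $\sum_{k,k'}d\alpha\,d\alpha'/k!\,k'!$ as $dm\,dp\,dp'$, where $m$ is a measure on shapes. For a shape with distinct points in each group, put
\[
U(t)=F_N(\alpha_1+t,\ldots,\alpha_k+t,\alpha'_1,\ldots,\alpha'_{k'}),\qquad t_{ij}=t+\alpha_i-\alpha'_j .
\]

\begin{prop}\label{dom}
The function $e^{2ht}\|U(t)\|^2$ has a limit as $t\to+\infty$. For $t\ge2$ it is bounded by a function $M$ of the shape which satisfies $\int N^jM\,dm<\infty$ for all $j$.
\end{prop}

\begin{proof}
We first continue $U$ to the strip. Let $G=e^{-\sum\theta_j^2}\prod_{i<j}\ch\frac12\theta_{ij}\cdot F_N$. By Proposition \ref{limitF}, its Fourier transform $\hat G(y)$ decreases rapidly. Shift the contours of $\theta_1,\ldots,\theta_k$ by $2\pi i$ one after another, using \eqref{F2}. This shows that $e^{2\pi(y_1+\cdots+y_k)}\hat G(y)$ also decreases rapidly. Hence $G$ is bounded and holomorphic on the strip as a function of the common shift of $\theta_1,\ldots,\theta_k$. So $U$ is meromorphic there, with poles only at $t_{ij}=\pi i$. By \eqref{F1}, it satisfies an equation \eqref{qkz} with the $kk'$ factors $S(t_{ij})$ and with $\mathcal C^k$ in place of $\mathcal C$.

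Put
\[
\chi(\theta)=\frac{1-w}{(1+w)^2},\quad w=e^{-(\theta-\pi i)/2},\qquad\mathbf U(t)=U(t)\prod_{i,j}\chi(t_{ij}).
\]
Then $\mathbf U$ is holomorphic and $O(e^{C|t|^2})$ on the strip. On both edges we have $|\chi(\theta)|^2=1/(1+e^{-\Re\theta})$, and so $\|\mathbf U(t+2\pi i)\|=\|\mathbf U(t)\|$ for real $t$. By Proposition \ref{gap} and the Phragm\'en-Lindel\"of theorem, $\mathbf U$ and $e^{ht}\mathbf U$ are bounded on the strip. Hence $e^{ht}U$ is bounded in a half-strip. By \eqref{Sasym}, Lemma \ref{cauchy} applies to each of its components, so it has a limit.

Set $M_0=\int_\R\|\mathbf U(t)\|^2dt$. By the three lines theorem, $M_0$ also bounds the integral over every horizontal line of the strip. We have
\[
\int N^jM_0\,dm\le\bar\nu\Bigl[N^j\sum_{\mathcal J\subset\{1,\ldots,N\}}\ \prod_{i\in\mathcal J,\,i'\notin\mathcal J}\frac1{1+e^{-\theta_{ii'}}}\Bigr].
\]
Orient each pair $\{i,i'\}$ independently, from $i$ to $i'$ with probability $1/(1+e^{-\theta_{ii'}})$. The sum over $\mathcal J$ is the expected number of subsets $\mathcal J$ such that all edges between $\mathcal J$ and its complement leave $\mathcal J$. Any two such subsets are nested, so there are at most $N+1$ of them. By \eqref{sum}, $\int N^jM_0\,dm$ is finite.

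For $\Re t\ge1$, the normalization \eqref{pp} gives $\Re t_{ij}\ge1$ and $\sum_{i,j}e^{-c\Re t_{ij}}\le1$. By \eqref{fasym}, the products
\[
\prod_{i,j}|\chi(t_{ij})|\qquad\text{and}\qquad\Omega(t)=\prod_{i,j}\frac{f_\infty e^{h'\Re t_{ij}}}{|f(t_{ij})|}
\]
are therefore bounded above and below by positive constants which depend only on $\eta$. By Proposition \ref{sub}, the function $e^{2h\Re t}\Omega(t)^2\|U(t)\|^2$ is subharmonic on the half-cylinder $\Re t>1$. We have seen that it is bounded. So its supremum over $\Re t\ge2$ is attained on the circle $\Re t=2$. There it is at most its mean over a disc of radius $1$, which is at most $CM_0$. We can take $M=CM_0$.
\end{proof}

\section{Formula for the long distance asymptotics}

For $k,k'$ odd and $\alpha\in\R^k$, $\alpha'\in\R^{k'}$, set
\[
\mathcal A(\alpha,\alpha')=\lim_{t\to+\infty}e^{t/2\eta}\,\|F_{k+k'}(\alpha_1+t,\ldots,\alpha_k+t,\alpha')\|^2 .
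\]
Combining Theorem \ref{expansion} with Proposition \ref{dom}, we arrive at the main result.

\begin{thm}\label{main}
Let $\Delta=-\cos\pi\eta$ with $\frac12<\eta<1$. For $n\ge1$ we have
\[
\langle\sigma^z_0\sigma^z_n\rangle=-G_+(n)+(-1)^nG_-(n),\qquad G_\pm(n)=\int_{(0,1)}y^{n-1}d\rho_\pm(y),
\]
with uniquely determined finite positive measures $\rho_\pm$. As $n\to\infty$,
\[
n^2G_+(n)\to\frac1{\pi^2\eta},\qquad n^{1/\eta}G_-(n)\to A,
\]
where
\begin{equation}\label{A}
A=4\sum_{k,k'\ \mathrm{odd}}\frac1{k!\,k'!}\int\mathcal A(\alpha,\alpha')\exp\Bigl(-2\sum_ie^{-\alpha_i}-2\sum_je^{\alpha'_j}\Bigr)d\alpha\,d\alpha' .
\end{equation}
The series converges, and with $f_\infty$ as in \eqref{fasym},
\begin{equation}\label{lower}
A\ge\frac{2^{1-1/\eta}}{\pi^2\eta^2}\,f_\infty^2\,\Gamma\Bigl(\frac1{2\eta}\Bigr)^2>0 .
\end{equation}
In particular, $(-1)^nn^{1/\eta}\langle\sigma^z_0\sigma^z_n\rangle\to A$.
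\end{thm}

\begin{proof}
Since $|B|=1$, \eqref{exp} gives $\langle\sigma^z_0\sigma^z_n\rangle=-\nu[(1-B)^2B^{n-1}]$. The density $\|F_k\|^2$ does not depend on the common translation of the rapidities. Shift this variable by $-\pi i/2$. No pole is crossed, and $B\to1$ at both ends because $k$ is even. We get
\[
\langle\sigma^z_0\sigma^z_n\rangle=-\nu\bigl[(1-\beta)^2\beta^{n-1}\bigr],\qquad\beta=\prod_j\tanh\frac{\theta_j}2 .
\]
The integral of $(1-\beta)^2$ over the translations is at most $C(N+\ell)$. So the series converges absolutely by \eqref{sum}. Let $\rho_\pm$ be the distribution of $|\beta|$ under $(1-\beta)^2\nu$, restricted to $\pm\beta>0$. This gives the decomposition. It is unique, because a signed measure on $[-1,1]$ is determined by its moments.

Write $|\beta|=e^{-\varepsilon}$, so that
\begin{equation}\label{eps}
\varepsilon=2\sum_j\sum_{m=1,3,\ldots}\frac{e^{-m|\theta_j|}}m .
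\end{equation}
Let $n\ge2$. The integrand of $n^2G_+(n)$ is $n^2e^{-(n-1)\varepsilon}(1-e^{-\varepsilon})^2$. It is at most $(n\varepsilon)^2e^{-n\varepsilon/2}$, which is uniformly bounded and tends to zero pointwise. Fix a configuration and integrate over its translations $t$. Those with rapidities of both signs form an interval of length $\ell$, so their contribution is at most $C\ell$ and tends to zero. On each of the two remaining half-lines we have $|d\varepsilon/dt|\ge\varepsilon$, and the ratio of the two sides tends to $1$ as $\varepsilon\to0$. So each half-line gives a uniformly bounded contribution, which tends to $\int_0^\infty ye^{-y}dy=1$. By \eqref{sum} and dominated convergence,
\[
n^2G_+(n)\to2\bar\nu[1]=\frac1{\pi^2\eta}.
\]

The condition $\beta<0$ means that there are an odd number of positive rapidities $\alpha_i$ and an odd number of negative ones $\alpha'_j$. By \eqref{pp} and \eqref{eps},
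\[
\varepsilon\ge2N^{-2s}(e^{-p}+e^{p'}).
\]
In the region $p-p'<2$ this gives $\varepsilon\ge N^{-2s}$. The contribution of this region to $G_-(n)$ is at most $C_jn^{-j}\bar\nu[\ell N^{2sj}]$ for every $j$, so it is negligible.

In the region $p-p'\ge2$, replace $\alpha$ by $\alpha+\log n$ and $\alpha'$ by $\alpha'-\log n$. Since $1/\eta=4h$, the integrand of $n^{1/\eta}G_-(n)$ converges almost everywhere to that of \eqref{A}. By Proposition \ref{dom}, it is bounded by
\[
4M\,e^{-2h(p-p')}\exp\bigl(-N^{-2s}(e^{-p}+e^{p'})\bigr).
\]
The integral of this function with respect to $dm\,dp\,dp'$ is $4\Gamma(2h)^2\int N^{8sh}M\,dm$, which is finite. Hence \eqref{A} converges, and it is the limit of $n^{1/\eta}G_-(n)$.

All terms of \eqref{A} are non-negative. For $k=k'=1$, \eqref{Ftwo} and \eqref{fasym} give
\[
\mathcal A(\alpha,\alpha')=\frac{f_\infty^2}{2\pi^2\eta^2}\,e^{-2h(\alpha-\alpha')},
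\]
and this term equals the right side of \eqref{lower}. The last assertion follows from $1/\eta<2$.
\end{proof}

As a check, the right side of \eqref{lower} tends to the free fermion value $2/\pi^2$ as $\Delta\to0$. At $\Delta=\frac12$ it is about $0.42$, while the value of $A$ conjectured in \cite{Lu} is about $0.43$.

\appendix
\section*{Appendix\quad Theta functions and contractions}
\setcounter{section}{1}\setcounter{equation}{0}

With $\mathsf q=e^{-L/t}$, we set
\begin{align*}
[u]_t&=\sin\frac{\pi u}t\prod_{l\ge1}(1-\mathsf q^{2l})\Bigl(1-2\mathsf q^{2l}\cos\frac{2\pi u}t+\mathsf q^{4l}\Bigr),\\
\{u\}_t&=\sum_{l\in\Z}(-1)^l\mathsf q^{l^2}e^{2\pi ilu/t}.
\end{align*}
As $L\to\infty$ they tend to $\sin\frac{\pi u}t$ and $1$. For $|\Im u|\le L/2\pi$, the ratio $[u]_t/\sin\frac{\pi u}t$ tends to $1$ uniformly, and $\{u\}_t$ is bounded. By Jacobi's transformation, up to positive constants they equal
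\[
x^{u^2/t-u}(x^{2u};x^{2t})_\infty(x^{2t-2u};x^{2t})_\infty\qquad\text{and}\qquad\sum_{j\in\Z}x^{(u+t/2+jt)^2/t}.
\]

Let $O_1,\ldots,O_n$ be exponentials with data $(c^{(i)}_k,p_i)$, and put
\[
g_{ij}(w)=\exp\Bigl(-\sum_{k>0}c_k^{(i)}c_k^{(j)}\gamma_k\frac{w^k}k\Bigr).
\]
The exchange factor of $O_1(u_1)$ and $O_2(u_2)$ is $w^{-p_1p_2/2rs}g_{12}(w)/g_{12}(1/w)$, where $w=z_2/z_1$. If $\sum p_i=0$, then
\begin{multline}\label{trace}
\tr_{\F_P}\bigl(y^{\deg}O_1(u_1)\cdots O_n(u_n)\bigr)\\
=\frac{\prod_iz_i^{p_iP/2rs}}{(y;y)_\infty}\prod_{i<j}\Bigl(\frac{z_i}{z_j}\Bigr)^{p_ip_j/4rs}g_{ij}\Bigl(\frac{z_j}{z_i}\Bigr)\prod_{i,j}\prod_{l\ge1}g_{ij}\Bigl(y^l\frac{z_j}{z_i}\Bigr).
\end{multline}
The contractions are
\begin{gather*}
g_{\Phi\Phi}=\frac{(x^2w,x^{2r+2}w;x^4,x^{2r})_\infty}{(x^4w,x^{2r}w;x^4,x^{2r})_\infty},\qquad
g_{\Psi\Psi}=\frac{(w,x^{2r+2}w;x^4,x^{2s})_\infty}{(x^2w,x^{2r}w;x^4,x^{2s})_\infty},\\
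g_{\Phi\Psi}=\frac{(x^3w;x^4)_\infty}{(xw;x^4)_\infty},\quad
g_{\Phi\Xi}=\frac{(x^{2r-1}w;x^{2r})_\infty}{(xw;x^{2r})_\infty},\quad
g_{\Psi\Xi'}=\frac{(x^{2s+1}w;x^{2s})_\infty}{(w/x;x^{2s})_\infty},\\
g_{\Xi\Xi}=(1-w)\frac{(x^2w;x^{2r})_\infty}{(x^{2r-2}w;x^{2r})_\infty},\qquad
g_{\Xi'\Xi'}=(1-w)\frac{(x^{-2}w;x^{2s})_\infty}{(x^{2s+2}w;x^{2s})_\infty},\\
g_{\Phi\Xi'}=g_{\Psi\Xi}=1-w,\qquad g_{\Xi\Xi'}=\frac1{(1-xw)(1-w/x)}.
\end{gather*}
In particular, $s_0(i\theta/\pi)$ is given by \eqref{S0} with the integral replaced by its trapezoidal sum of step $\ep$.

Let $y=x^4$ in \eqref{trace}. Up to constants, the contribution of $\Xi(v)$ standing to the left of $\Xi(v')$, and that of $\Xi(v-\frac12)$ with the pair $\Phi^0_+(-1),\Phi^0_+(0)$, are respectively
\begin{equation}\label{pairs}
x^{-\eta(v'-v)^2}\frac{[v'-v]_1}{[1-v'+v]_r}\qquad\text{and}\qquad\frac{x^{\eta v^2}}{[v]_1}\times
\begin{cases}-[v+1]_r&\text{to the left of the pair,}\\ [v]_r&\text{inside the pair,}\\-[v-1]_r&\text{to the right of the pair.}\end{cases}
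\end{equation}

Finally, we indicate the direct check of the weights in Proposition \ref{rel}. Put
\[
X=\frac{\Psi^0_+(u_1)\Psi^0_+(u_2)\Xi'(v)}{[v-u_1+\frac12]_s[v-u_2+\frac12]_s}.
\]
On $\F_P$ we have
\begin{align*}
\Psi^0_+(u_1)\Psi^0_-(u_2)&=\oint X\,[v-u_1+\tfrac12]_s\{v-u_2-\tfrac12+P\}_s,\\
\Psi^0_-(u_1)\Psi^0_+(u_2)&=-\oint X\,\{v-u_1+\tfrac12+P\}_s[v-u_2-\tfrac12]_s .
\end{align*}
The two coefficients of $X$ span a two-dimensional space of theta functions of $v$, which is preserved by $u_1\leftrightarrow u_2$. Evaluation at $v=u_1+\frac12$ and $v=u_2-\frac12$ gives \eqref{Rt}. These two points pinch the contour at $u_2=u_1+1$, which gives the residue in \eqref{inv}. For $\Phi$ the same formulas hold with $s$ replaced by $r$ and the signs of $v,u_1,u_2$ in the theta functions reversed. At $u_2=u_1+1$ the two integrands are then opposite, and the sum in \eqref{inv} reduces to a single residue.

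\end{document}
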